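\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}
\usepackage{fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\cR{\mathcal{R}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\MI}{\mathrm{I}}
\newcommand{\hel}{\mathsf{h}}
\newcommand{\pairs}{\mathrm{Pairs}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Sample-Space Tradeoffs for Every Frequency Statistic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A frequency statistic of a distribution $p$ is a sum $\sum_j g(p_j)$. When it is estimated from a stream of independent samples, the number of samples $t$, the space $s$ and the number of passes $\ell$ can be traded against each other. This tradeoff is understood in a few special cases, notably frequency moments, where it follows from lower bounds for the needle problem. We give a characterization that applies to every function $g$, with no monotonicity or smoothness assumption.

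For relative error, we determine the least possible value of $\ell s t$ for every nonnegative $g$, up to factors polynomial in the logarithms and in $1/\eps$, and a constant factor in the accuracy $\eps$. It equals the cost of the hardest needle problem that the statistic can detect, and it is attained by a one-pass algorithm which stores a single item. For additive error, we determine the optimal error for every bounded $g$ as a function of $\ell$, $s$ and $t$, up to polylogarithmic factors.

The lower bounds rest on two inequalities for multi-pass algorithms. The first says that mean-preserving perturbations of an arbitrary distribution are hard to detect. The second says the same for a small systematic drift of the probabilities, and is proved using a sparse form of the Gap-Hamming lower bound.
\end{abstract}

\section{Introduction}

A \emph{frequency statistic} of a distribution $p$ over $[n]$ is a sum
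$$
G(p)=\sum_{j\in[n]} g(p_j), \qquad g(0)=0.
$$
Frequency moments and entropy have this form. Alon, Matias and Szegedy \cite{AMS} asked how much space is needed to estimate general functions of the frequencies, and for adversarial streams their question led to the zero-one laws of \cite{BO,BCWY}. We study it for \emph{stochastic streams} \cite{CMVW}, which consist of independent samples from $p$. Here the length of the stream is a resource as well, so the answer is a tradeoff.

An $(\ell,s,t)$-algorithm makes $\ell$ passes over the same $t$ samples and keeps $s$ bits between samples. Its transitions are arbitrary, and may depend on the time and on a free random string. A sample equals $j$ with probability $p_j\in[0,1/2]$, and is a blank symbol with the remaining probability $1-\sum_j p_j\ge0$.\footnote{Blanks stand for traffic that the statistic ignores, and our hard instances use them. Since $g$ may be discontinuous, a hard instance cannot be rescaled to have total mass exactly one.} We assume $n\ge4$ and consider two tasks.
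\begin{itemize}
\item \textbf{Relative error:} for $g:[0,1/2]\to[0,1]$, output $\min(G(p),1)\pm\eps$ with probability $2/3$. After rescaling and truncating $g$, this is the task of approximating any nonnegative statistic within a factor $1\pm\eps$, at a given order of magnitude.
\item \textbf{Additive error:} for bounded $g:[0,1/2]\to\mathbb{R}$, output $\hat G$ so that $\sup_p\E|\hat G-G(p)|$ is as small as possible.
\end{itemize}

\paragraph{Needles and relative error.}
Suppose that most of the stream comes from a \emph{haystack} of items of probability $p$, and a fraction $\phi$ comes from \emph{needles} of probability $q$. Let
$$
\Delta(p,q)=(\sqrt p-\sqrt q)^2 .
$$
One can store a sample and count its occurrences for about $1/\Delta(p,q)$ steps, which reveals whether it is a needle. Repeating this $1/\phi$ times finds a needle, so $st\approx1/(\phi\Delta(p,q))$ suffices. The classical needle problem \cite{AMOP,CMVW} has one needle in a very light haystack, where $\phi=q$ and $\Delta\approx q$. Lovett and Zhang \cite{LZ} proved that $\ell st\approx1/q^2$ is optimal in this case up to a logarithm, which was removed by Braverman et al.\ \cite{BGL}.

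Our first result is that needle problems are the only obstruction to relative error. Let $\kappa(p)=g(p)+p+1/n$. A haystack can contain about $1/\kappa(p)$ items before it exhausts the value $G=1$, the probability mass or the domain. The following parameter is roughly the largest value of $1/(\phi\Delta)$ over the needle problems in which the needles change $G$ noticeably.

\begin{definition}[Needle complexity]
$\beta_\eps(g)$ is the least $\beta\in[1,\infty]$ such that for all $p,q\in(0,1/2]$,
\begin{equation}\label{eq:beta}
g(q)\le\frac qp\Big(g(p)+\kappa(p)\big(\eps+\beta\,\Delta(p,q)\big)\Big)+\frac\eps n .
\end{equation}
\end{definition}

\begin{theorem}[Main theorem, relative error]\label{thm:rel}
There is an absolute constant $C$ such that the following holds for every $g$ and every $\eps\le1/100$.
\begin{enumerate}
\item Any $(\ell,s,t)$-algorithm with error $\eps$ satisfies $\ell st\cdot(\log(nt)/\eps)^C\ge\beta_{C\eps}(g)$.
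\item Let $\beta=\beta_\eps(g)<\infty$. There is a one-pass algorithm with error $C\eps$ which uses $O(\log(n\beta/\eps))$ bits and $O(\beta\eps^{-3}\log^2(n\beta/\eps))$ samples.
\end{enumerate}
\end{theorem}

Thus for constant $\eps$, any $(\ell,s,t)$-algorithm for any nonnegative statistic can be replaced by a one-pass algorithm with logarithmic space, $\tilde O(\ell st)$ samples and error $O(\eps)$. The new algorithm holds one item at a time.

\paragraph{The full tradeoff for additive error.}
For additive error we obtain the whole tradeoff, with no polynomial loss in the accuracy. Let $L=\lceil C\log(nt)\rceil$ for a large constant $C$, and let $N(x)=1/(x+1/n)$, which is about the largest possible number of items of probability $x$. The \emph{width} of an interval $J=[a,b]$ is $\omega(J)=\sqrt b-\sqrt a$. Let $E_1(J)$ be the error of the best uniform approximation of $g$ on $J$ by an affine function. With $J=[a,b]$ ranging over subintervals of $[0,1/2]$ and $P$ over polynomials, define
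\begin{align*}
A(t)&=\sup_{\omega(J)=1/\sqrt t}\ \inf_{\deg P\le L^2}\ \sup_{x\in J}\ N(x)\,|g(x)-P(x)|,\\
M(t,S)&=\sup_{\omega(J)\ge1/\sqrt t}\ \frac{N(b)\,E_1(J)}{\omega(J)\sqrt{t\min(S,N(b))}},\\
\cR(t,S)&=\|g\|_\infty/\sqrt t+A(t)+M(t,S).
\end{align*}
The term $A$ measures the features of $g$ which are too fine to be seen with $t$ samples. Space enters only through $M$.

\begin{theorem}[Main theorem, additive error]\label{thm:add}
Let $g$ be bounded and let $t\ge\log^2n$ be a power of two.
\begin{enumerate}
\item Any $(\ell,s,t)$-algorithm has additive error at least $\cR(t,\ell s)/L^{O(1)}$.
\item For every $S\ge1$ there is a one-pass algorithm with $S\,L^{O(1)}$ bits, $t\,L^{O(1)}$ samples and additive error at most $L^{O(1)}\,\cR(t,S)$.
\end{enumerate}
All the implied constants are absolute.
\end{theorem}

In particular, for every statistic, $\ell$ passes with space $s$ can be replaced by one pass with space $\ell s$, up to polylogarithmic factors.

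\subsection{Applications}

The two theorems reduce questions about streaming algorithms to calculations with a function of one variable. In the first two examples $\eps$ is a small constant, and in the last two $t\ge n$.
\begin{itemize}
\item For the moment $F_k$ with $k\ge2$, take $g(x)=\min(1,n^{k-1}x^k/2)$. Then $\beta_\eps=\Theta(n^{2-2/k})$, attained at $p=1/n$ and $q=n^{1/k-1}$. At $t\approx n$ this is the known space bound $\tilde\Omega(n^{1-2/k})$ \cite{LZ,BGL}.
\item The function $g(x)=\min(x/r,r/x)$, where $r\ge n^{-2}$, is a soft count of the items of probability near $r$. Here $\beta_\eps=\Theta(r^{-3/2})$, attained at $p=\sqrt r$ and $q=r$. The hardest needle is much \emph{lighter} than its haystack.
\item For $\sum_jp_j^\alpha$ with $1/2<\alpha<1$, the optimal additive error is
$$\tilde\Theta\Big(n/t^\alpha+n^{3/2-\alpha}/\sqrt{t\min(\ell s,n)}\Big).$$
\item For entropy it is $\tilde\Theta\big(n/t+\sqrt{n/(t\min(\ell s,n))}\big)$.
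\end{itemize}

\subsection{Proof approach}

We prove the lower bounds for \emph{Poisson streams}, in which each item $j$ arrives according to an independent Poisson process of rate $\lambda_j\in[0,1]$ during the time interval $[0,T]$. Here $T$ is a power of two. A Poisson algorithm makes $\ell$ passes, uses $s$ bits and outputs a number in $[0,1]$. We write $F(\lambda)$ for its expected output. Its \emph{advantage} between two distributions over $\lambda$ is the absolute difference between the two values of $\E F(\lambda)$.

The usual method cuts the stream into intervals and gives each interval to a player. The difficulty is that a player has unlimited memory, and may detect a needle alone. Lovett and Zhang \cite{LZ} handle this by choosing random intervals which contain one occurrence of the needle each. This is not available to us, since we have many needles at once, and the haystack items may be more frequent than the needles. We keep their idea of using intervals at all dyadic scales, but we replace the reduction to set-disjointness by a direct bound on how $F$ depends on $\lambda$.

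\subsection{Needles in an arbitrary haystack}

Our first inequality holds around every vector of rates.

\begin{theorem}[Mean-preserving perturbations]\label{thm:spread}
Let $p\in[0,1]^n$, and let $q_1,\ldots,q_n\in[0,1]$ be independent random variables with $\E q_j=p_j$ and $\Var(q_j)\le\eta p_j$. Then
$$
|\E F(q)-F(p)|=O\big(\eta\cdot\ell sT\cdot\log^3(nT)\big).
$$
\end{theorem}

To prove it we change one rate, and follow the likelihood ratio of the memory states up the dyadic tree of intervals. Each merge of two intervals creates a second-order term, and we charge it to the information which their endpoints hold about that item. Needles which are much lighter than the haystack need a further argument, as they are hard only if the support of the haystack is hidden. Together the two arguments handle all pairs $p,q$.

\begin{definition}[General needle problem]\label{def:needle}
Let $p,q\in(0,1/2]$ and $0<m,k\le n/4$ be real numbers with $\phi:=kq/(mp)\le1/4$. The rates of the items are independent.
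\begin{itemize}
\item \textbf{Haystack:} an item has rate $p$ with probability $m/n$, and rate $0$ otherwise.
\item \textbf{Planted, $q\ge p/2$:} start from the haystack. Each rate $p$ becomes $q$ with probability $k/m$, and otherwise becomes $p(1-\phi)/(1-k/m)$.
\item \textbf{Planted, $q<p/2$:} an item has rate $p$ with probability $(1-\phi)m/n$, rate $q$ with probability $k/n$, and rate $0$ otherwise.
\end{itemize}
In every case the expected total rate is $mp$.
\end{definition}

\begin{theorem}\label{thm:needle}
The advantage in the general needle problem is $O(\phi\,\Delta(p,q)\cdot\ell sT\cdot\log^3(nT))$.
\end{theorem}

\subsection{Drift and sparse Gap-Hamming}

For additive error there is a second obstruction, in which many rates move slightly and in a systematic way. Fix some disjoint pairs of items. In the distribution $\pairs(u,v)$, independently in each pair, a random member gets rate $u$ and the other gets rate $v$. All other rates are zero.

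\begin{theorem}[Drift]\label{thm:drift}
Let $1/T\le x\le1$, $h>0$ and $u,v,u+h,v+h\in[x/4,x]$. The advantage between $\pairs(u,v+h)$ and $\pairs(u+h,v)$ is $O\big(h\sqrt{\ell sT/x}\cdot\log^2(nT)\big)$.
\end{theorem}

The bound does not depend on the number of pairs. It is what one would get by counting $\ell s$ of the pairs and ignoring the rest. We prove it by splitting the derivative of $F$ into inner products of sparse vectors, one for each dyadic interval.

\subsection{Related works}

The closest works are the needle lower bounds of \cite{LZ,BGL}. For the classical needle problem they have better logarithmic factors than Theorem~\ref{thm:spread}. Lower bounds for uniformity testing \cite{DGKR} and the streaming switching lemma \cite{Dinur} are of a similar type to that theorem, for particular perturbations.

For entropy, algorithms which hold one item at a time were given in \cite{ABIS,AMNW}. The idea goes back to \cite{AMS}, and our first algorithm adds a random stopping rule to it. A recent preprint \cite{Ent} finds the sample complexity of streaming entropy estimation including logarithmic factors, which our theorems do not resolve. We are not aware of an earlier characterization for general $g$ in stochastic streams. The zero-one laws of \cite{BO,BCWY} concern adversarial streams, and separate small space from large space.

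Without a space bound, the role of polynomial approximation is well known \cite{VV,WY,JVHW}, and we treat the term $A(t)$ by the methods of these papers. The telescoping sum in our second algorithm is antithetic multilevel Monte Carlo \cite{GS}. Claim~\ref{claim:absent} uses the cut-and-paste lemma of \cite{BJKS} and the conditioning of \cite{BBCR}. Lemma~\ref{lemma:ghd} is a sparse variant of the Gap-Hamming and correlation bounds of \cite{CR,HLPS}, and its proof is in the spirit of the variance decomposition of \cite{SY}.

\paragraph{Paper organization.}
Section~\ref{sec:needle} contains the proofs of Theorems~\ref{thm:spread} and~\ref{thm:needle}, and Section~\ref{sec:drift} that of Theorem~\ref{thm:drift}. Relative error is treated in Section~\ref{sec:rel} and additive error in Section~\ref{sec:add}. Section~\ref{sec:open} lists open problems.

\section{Lower bounds for needles}\label{sec:needle}

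\paragraph{Notations.}
We write $X\lesssim Y$ for $X=O(Y)$ with an absolute constant, and $y^+,y^-$ for the positive and negative parts of $y$. The squared Hellinger distance $\hel^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$ is at most the KL divergence. Let $\Phi(y)=\min(y^2,|y|)$. Considering $b\le u$ and $b>u$ separately gives
\begin{equation}\label{eq:young}
ab\le u^2\big(\Phi(a/u)+\Phi(b/u)\big)\qquad\text{for }0\le a\le u,\ b\ge0 .
\end{equation}
We first justify the use of Poisson streams.

\begin{lemma}\label{lemma:poisson}
For every integer $d\ge1$, an $(\ell,s,t)$-algorithm can be simulated on a Poisson stream with $\ell$ passes, $s+O(\log 2d)$ bits and $T=O(dt)$. If the rates are $p$ and $\sum_jp_j\le1/2$, then the simulation has statistical error at most $t2^{-d}$.
\end{lemma}

\begin{proof}
Let $\bar p=\sum_jp_j$. Each sample is produced in its own time slot of length $24d$. Run a walk which starts at $1$, goes down at each arrival, and goes up at each tick of a rate-one Poisson clock. The clock is read from the random string, so it is the same in all passes. If the walk hits $0$, the sample is the item which just arrived. If it first reaches $4d$ or the slot ends, the sample is blank.

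Without the two cutoffs the walk hits $0$ with probability exactly $\bar p$. Labels are independent of arrival times, so the sample is then $j$ with probability $p_j$. The walk returns from $4d$ with probability at most $2^{-4d}$. As $(2/3)^{\text{height}}e^{\text{time}/12}$ is a supermartingale, it first hits $0$ after the slot ends with probability at most $e^{-2d}$.
\end{proof}

\paragraph{Local transcripts.}
Fix a Poisson algorithm. By averaging we may fix its random string. Halve $[0,T]$ repeatedly until the intervals have length at most $1/n$. We call all these intervals \emph{dyadic} and the smallest ones \emph{leaves}. There are $K=O(\log(nT))$ levels.

The \emph{local transcript} $\pi_I$ of a dyadic interval $I$ consists of the states in which the algorithm enters and leaves $I$ in each pass. It has at most $2\ell s$ bits. Let $Q_I(\pi_I)$ be the probability, over the randomness inside $I$, that in every pass the given entering state leads to the given leaving state. We may assume that $Q_I>0$ always: let the algorithm jump to a random state with a tiny probability at the end of each leaf, and let this probability tend to zero.

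Disjoint intervals have independent arrivals. Hence for any partition of $[0,T]$ into dyadic intervals, a consistent tuple of local transcripts has probability $\prod_IQ_I(\pi_I)$. If $I$ has children $I_1,I_2$ then
\begin{equation}\label{eq:merge}
Q_I=\sum Q_{I_1}Q_{I_2},
\end{equation}
where the sum is over the states at the midpoint. Given $\pi_I$, these states have law $Q_{I_1}Q_{I_2}/Q_I$.

\subsection{Changing the rate of one item}

Fix rates $\lambda$, an item $j$, and $\delta\ge-\lambda_j$. Expectations are taken under $\lambda$. We define three functions of $\pi_I$.
\begin{itemize}
\item $\rho_I$ is the factor by which $Q_I$ changes when $\lambda_j$ is replaced by $\lambda_j+\delta$.
\item $r_I$ is the factor by which $Q_I$ changes when one arrival of $j$ is added at a uniform time in $I$.
\item $y_I=\delta|I|(r_I-1)$. This equals $\delta\,\partial_jQ_I/Q_I$, the linear part of $\rho_I-1$.
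\end{itemize}
We have $\E r_I=1$. If $X_j$ is the number of arrivals of $j$ in $I$, then the Poisson size-bias formula gives $\E[X_j\mid\pi_I]=\lambda_j|I|r_I$. We measure the attention paid to $j$ in $I$ by
$$
H_{I,j}(\lambda)=\E\,\Phi(r_I-1).
$$

\begin{lemma}\label{lemma:tree}
For every dyadic $I$ there is a function $z_I\ge0$ of $\pi_I$ such that $\rho_I\ge1+y_I-z_I$ and
$$
\E z_I\lesssim\delta^2\Big(\frac{|I|}n+K\sum_{I'\subsetneq I}|I'|^2H_{I',j}\Big).
$$
\end{lemma}

\begin{proof}
Let $I$ be a leaf of length $w$. We claim that $\rho_I\ge e^{-\delta w}(1+\delta wr_I)^+$. For $\delta>0$, keep only the cases of zero or one additional arrival. For $\delta<0$, apply Bernoulli's inequality to $\rho_I=e^{-\delta w}\E[(1+\delta/\lambda_j)^{X_j}\mid\pi_I]$. In both cases $\rho_I\ge(1-\delta w)(1+\delta wr_I)$. So we can take $z_I=\delta^2w^2r_I$, whose mean is at most $\delta^2w/n$.

Now let $I$ have children of length $w$, which we index by $1,2$, and let $u=|\delta|w$. By \eqref{eq:merge},
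$$
\rho_I=\E[\rho_1\rho_2\mid\pi_I],\qquad y_I=\E[y_1+y_2\mid\pi_I].
$$
Let $x_i=\max(y_i-z_i,-1)$ if $\delta<0$, and $x_i=\max(y_i-z_i,-1,-u)$ if $\delta>0$. In the second case $\rho_i\ge e^{-u}$. So in both cases $\rho_i\ge1+x_i\ge0$, and
$$
\rho_1\rho_2\ge1+y_1+y_2-z_1-z_2+x_1x_2 .
$$
Write $\psi_i=u^2\Phi(r_i-1)=\min(y_i^2,u|y_i|)$. We claim that
$$
-x_1x_2\le(K+1)(\psi_1+\psi_2)+(z_1+z_2)/K .
$$
We may assume $x_1>0>x_2$, so $x_1\le y_1$. If $y_1>u$ then $\delta>0$, because $r_1\ge0$. Then $|x_2|\le u$ and $-x_1x_2\le uy_1=\psi_1$. If $y_1\le u$, we use $|x_2|\le y_2^-+\min(1,z_2)\le y_2^-+\sqrt{z_2}$. By \eqref{eq:young} we have $y_1y_2^-\le\psi_1+\psi_2$, and $y_1\sqrt{z_2}\le K\psi_1+z_2/K$. This proves the claim. We may therefore set
$$
z_I=\E\big[(1+1/K)(z_1+z_2)+(K+1)(\psi_1+\psi_2)\mid\pi_I\big].
$$
The lemma follows by unrolling this recursion, since $(1+1/K)^K\le e$.
\end{proof}

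The lemma bounds the likelihood ratio only from below. This is enough.

\begin{claim}\label{claim:twosided}
Consider a partition of $[0,T]$ into dyadic intervals, and a function $z\ge0$ of their local transcripts with $\prod_I\rho_I\ge1+\sum_Iy_I-z$. Then
$$
|F(\lambda+\delta e_j)-F(\lambda)-\delta\,\partial_jF(\lambda)|\le\E z .
$$
\end{claim}

\begin{proof}
The left side is $|\E[f\xi]|$, where $f\in[0,1]$ is the output and $\xi=\prod_I\rho_I-1-\sum_Iy_I$. Since $\E\xi=0$, it is at most $\E\xi^-\le\E z$.
\end{proof}

\subsection{Mean-preserving perturbations}

\begin{claim}\label{claim:budget}
For every $\lambda$ and every dyadic $I$ we have $\sum_j\lambda_j|I|\,H_{I,j}(\lambda)\lesssim\ell s$.
\end{claim}

\begin{proof}
A distribution with mean $r\mu$ has KL divergence at least $\mu(r\ln r-r+1)\gtrsim\mu\Phi(r-1)$ from the Poisson distribution of mean $\mu$. Hence $\lambda_j|I|H_{I,j}\lesssim\MI(X_j;\pi_I)$. The $X_j$ are independent, so these informations sum to at most the entropy of $\pi_I$.
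\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Let $b_j(\lambda)=T/n+K\sum_I|I|^2H_{I,j}(\lambda)$. Lemma~\ref{lemma:tree} for $[0,T]$ and Claim~\ref{claim:twosided} show that the Taylor remainder of $F$ in coordinate $j$ is $O(\delta^2b_j(\lambda))$. Claim~\ref{claim:budget} gives $\sum_j\lambda_jb_j(\lambda)\lesssim K^2\ell sT$.

We replace the $p_j$ by the $q_j$ one at a time. Let $U$ be the set of items not yet replaced, and let $\lambda$ be the current random vector of rates. Some $j\in U$ has $p_j\E b_j(\lambda)\lesssim K^2\ell sT/|U|$, and we replace it next. The change $\delta=q_j-p_j$ is independent of $\lambda$ and has mean zero. So the linear term vanishes, and $\E F$ changes by $O(\eta K^2\ell sT/|U|)$. Sum over $|U|=n,\ldots,1$.
\end{proof}

\subsection{Light needles}

Claim~\ref{claim:budget} says nothing about items of rate zero. We next show that if the haystack is hidden, then an absent item gets no more attention than a haystack item. Let $\lambda^{j}$ denote $\lambda$ with its $j$-th coordinate set to $0$.

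\begin{claim}\label{claim:absent}
Let the $\lambda_j$ be independent, each taking both values $0$ and $p$ with probability at least $\alpha$. If $I$ is dyadic and $p|I|\le1/2$, then
$$
\sum_j\E_\lambda H_{I,j}(\lambda^{j})\lesssim\frac{\ell s}{\alpha p|I|}.
$$
\end{claim}

\begin{proof}
View $\pi=\pi_I$ as the transcript of a two-party protocol. Alice holds $x=(x_1,\ldots,x_n)$, where $x_j$ lists the arrivals of $j$ in $I$. Bob holds $\lambda$, and privately generates the arrivals outside $I$. Let $c_j=(x_{<j},\lambda_{>j})$. The pairs $(x_j,\lambda_j)$ are independent, so
$$
\sum_j\MI(x_j;\pi\mid\lambda_j,c_j)\le\sum_j\MI(x_j;\pi\mid\lambda,x_{<j})\lesssim\ell s,
$$
and in the same way $\sum_j\MI(\lambda_j;\pi\mid x_j,c_j)\lesssim\ell s$.

Fix $j$ and condition on $c_j$. For $a\in\{0,1\}$ and $b\in\{0,p\}$, let $P_{ab}$ be the law of $\pi$ when Alice has $a$ arrivals of $j$, at a uniform time, and Bob has $\lambda_j=b$. The remaining inputs $x_{>j}$ and $\lambda_{<j}$ are independent, so $P_{ab}(\pi)=A_a(\pi)B_b(\pi)$ for some functions $A_a,B_b$. Therefore $\hel(P_{10},P_{0p})=\hel(P_{1p},P_{00})$, and the triangle inequality gives
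$$
\hel(P_{10},P_{00})\le\hel(P_{1p},P_{0p})+2\hel(P_{0p},P_{00}).
$$
If a random variable takes two values with probability at least $\gamma$ each, then its mutual information with $\pi$ is at least $\gamma/2$ times the squared Hellinger distance between the two conditional laws. Thus
$$
\MI(x_j;\pi\mid\lambda_j,c_j)\gtrsim\alpha p|I|\,\E\hel^2(P_{1p},P_{0p}),\qquad
\MI(\lambda_j;\pi\mid x_j,c_j)\gtrsim\alpha\,\E\hel^2(P_{0p},P_{00}).
$$
Together these give $\sum_j\E\hel^2(P_{10},P_{00})\lesssim\ell s/(\alpha p|I|)$.

Given $(\pi,c_j)$, Bob's input $\lambda_{<j}$ has the same law in the experiments defining $P_{10}$ and $P_{00}$. So revealing it does not change their distance, and then forgetting $x_{<j}$ cannot increase it. What remains is $\E(\sqrt{r_I}-1)^2$ at the rates $\lambda^j$, averaged over $\lambda$. The claim follows as $\Phi(r-1)\le6(\sqrt r-1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:needle}]
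First let $q\ge p/2$, so $k/m=\phi p/q\le1/2$. Condition on the haystack. Each rate $p$ is perturbed with mean zero and variance at most $2(k/m)(q-p)^2\le16\phi\Delta(p,q)\,p$. Theorem~\ref{thm:spread} gives the result.

Now let $q<p/2$. For $\theta\in[0,1]$, give each item rate $p$ with probability $(1-\theta\phi)m/n$, rate $q$ with probability $\theta k/n$, and rate $0$ otherwise. Write $F_j(\delta)=\E F(\lambda^j+\delta e_j)$. Then
$$
\frac{d}{d\theta}\E F=\frac{kq}n\sum_j\Big(\frac{F_j(q)-F_j(0)}q-\frac{F_j(p)-F_j(0)}p\Big).
$$
Since $kq/m=\phi p\le12\phi\Delta(p,q)$, it suffices to prove for $0<\delta\le p$ that
\begin{equation}\label{eq:light}
\sum_j|F_j(\delta)-F_j(0)-\delta F_j'(0)|\lesssim\delta K^2\ell sT\,n/m .
\end{equation}

Let $w$ be the largest dyadic length with $pw\le1/2$, and partition $[0,T]$ into intervals $I$ of length $w$. Apply Lemma~\ref{lemma:tree} to each of them at the rates $\lambda^j$. By Claim~\ref{claim:absent} with $\alpha=m/(2n)$,
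$$
\sum_j\sum_I\E z_I\lesssim\delta^2T+\delta^2K^2\,\frac{\ell sTn}{mp},
$$
which is within the bound in \eqref{eq:light}. If $w=T$ we are done by Claim~\ref{claim:twosided}.

Otherwise $pw>1/4$. We have $\rho_I\ge e^{-\delta w}\ge1/2$ and $y_I\ge-1/2$. Hence $\ln\rho_I\ge\ln(1+y_I)-2z_I\ge y_I-\Phi(y_I)-2z_I$, and
$$
\prod_I\rho_I\ge1+\sum_I\ln\rho_I\ge1+\sum_Iy_I-\sum_I\big(\Phi(y_I)+2z_I\big).
$$
As $\delta w\le1$, we have $\Phi(y_I)\le\delta w\,\Phi(r_I-1)$. Claim~\ref{claim:absent} then gives $\sum_j\sum_I\E\Phi(y_I)\lesssim\delta\,\ell sT\,n/m$, and \eqref{eq:light} follows from Claim~\ref{claim:twosided}.
\end{proof}

\section{Lower bounds for drift}\label{sec:drift}

The proof of Theorem~\ref{thm:drift} starts from a two-party inequality. Its important feature is the factor $\nu$, which will pay for the large number of short intervals.

\subsection{A sparse Gap-Hamming inequality}

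\begin{lemma}\label{lemma:ghd}
Let $X,Y\in\{-1,0,1\}^n$ have $2n$ independent coordinates of mean zero, each nonzero with probability at most $\nu$. Let $\pi$ be a random variable with at most $2^c$ values, such that $X$ and $Y$ are independent given $\pi$. Then
$$
\E\ip{Y,\E[X\mid\pi]}^2\lesssim\nu c .
$$
\end{lemma}

\begin{proof}
Let $\mu=\E[X\mid\pi]$, and let $\Sigma_X,\Sigma_Y$ be the covariance matrices given $\pi$. By conditional independence,
$$
\E\ip{X,Y}^2=\E\ip{Y,\mu}^2+\E\ip{Y,X-\mu}^2\ge\E\ip{Y,\mu}^2+\E\tr(\Sigma_X\Sigma_Y).
$$
Apply Gram--Schmidt to the centered coordinates of $X$ in increasing order, and to those of $Y$ in decreasing order. This gives $\Sigma_X=U^{\mathsf T}U$ and $\Sigma_Y=VV^{\mathsf T}$ with $U,V$ upper triangular. Hence $\tr(\Sigma_X\Sigma_Y)=\|UV\|_F^2\ge\sum_jU_{jj}^2V_{jj}^2$. Here $U_{jj}^2$ is the error of the best affine prediction of $X_j$ from $X_{<j}$, which is at least the expected conditional variance. The same holds for $V_{jj}^2$. With $\cF_j=(\pi,X_{<j},Y_{>j})$ we get
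$$
\E\tr(\Sigma_X\Sigma_Y)\ge\sum_j\E\big[\Var(X_j\mid\cF_j)\Var(Y_j\mid\cF_j)\big].
$$
Let $A_j,m_j$ be the conditional means of $X_j^2,X_j$ given $\cF_j$, and let $B_j,m_j'$ be those of $Y_j^2,Y_j$. Then $\E\ip{X,Y}^2=\sum_j\E[X_j^2Y_j^2]=\sum_j\E[A_jB_j]$, and so
\begin{equation}\label{eq:ghd}
\E\ip{Y,\mu}^2\le\sum_j\E\big[m_j^2B_j+m_j'^2A_j\big].
\end{equation}

Let $i_j=\MI(X_j;\cF_j)+\MI(Y_j;\cF_j)=\MI(X_j;\pi\mid X_{<j})+\MI(Y_j;\pi\mid Y_{>j})$, so $\sum_ji_j\lesssim c$. By symmetry it remains to show that $\E[m_j^2B_j]\lesssim\nu i_j$. We drop the index $j$. Let $a=A-\E A$ and $b=B-\E B$, and let $\Psi(y)=\nu^2\Phi(y/\nu)$. Pinsker's inequality gives $\E m^2\lesssim i$. The KL divergence between bits of means $A$ and $\E A$ is at least $a^2/(2\nu+2|a|)$, and similarly for $B$. So $\E\Psi(a)+\E\Psi(b)\lesssim\nu i$. Since $m^2\le A$,
$$
m^2B\le2\nu m^2+A(B-2\nu)^+\le2\nu m^2+\Psi(b)+a^+b^+ .
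$$
Finally $\E[ab]=0$, because $\E[AB]=\E[X_j^2Y_j^2]=\E A\,\E B$. Hence $\E[a^+b^+]\le\E[a^+b^-+a^-b^+]$. As $a^-,b^-\le\nu$, inequality \eqref{eq:young} bounds this by $2\E[\Psi(a)+\Psi(b)]$.
\end{proof}

\subsection{Splitting the derivative among intervals}

\begin{proof}[Proof of Theorem~\ref{thm:drift}]
It suffices to bound the derivative of $\E F$ under $\pairs(u+h,v-h)$ at $h=0$, for $x/4\le v\le u\le x$. Let $\sigma_j=1$ if the first member of pair $j$ gets rate $u$, and $\sigma_j=-1$ otherwise. Generate the stream as follows. Both members get \emph{noise} arrivals at rate $v$, and the member of rate $u$ also gets \emph{signal} arrivals at rate $u-v$. We realize the perturbation by changing the noise rates to $v\pm h$. Give a noise arrival the sign $+1$ if it belongs to the first member of its pair, and $-1$ otherwise. Let $Z_{I,j}$ be the sum of the signs of pair $j$ in $I$. If $f$ is the output, then the derivative is
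$$
\frac1v\,\E\Big[f\sum_j\sigma_jZ_{[0,T],j}\Big].
$$

Let $w_0$ be the largest dyadic length with $xw_0\le1$. Set $Y_{I,j}=\sigma_j$ if $I$ is maximal among the dyadic intervals of length at most $w_0$ which contain no signal of pair $j$. Set $Y_{I,j}=0$ otherwise. Then
$$
\sum_j\sigma_jZ_{[0,T],j}=\sum_I\ip{Y_I,Z_I}+W,
$$
where $W$ comes from the leaves which contain a signal of the pair in question. For each pair these leaves have expected total length at most $T/n$, so $\E W^2\lesssim xT$.

Fix a dyadic length $w\le w_0$. Let $\pi$ consist of the local transcripts of all intervals of length $w$, so $\pi$ determines $f$. Let $\cG$ consist of $\sigma$ and all signal arrivals, and let $S_I=\E[\ip{Y_I,Z_I}\mid\pi,\cG]$. Given $(\pi,\cG)$, the noise in different intervals is independent. Hence for $I\ne I'$ we have $\E[S_IS_{I'}]=\E[\ip{Y_I,Z_I}\ip{Y_{I'},Z_{I'}}]=0$, and
\begin{equation}\label{eq:level}
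\Big|\E\Big[f\sum_{|I|=w}\ip{Y_I,Z_I}\Big]\Big|\le\Big(\sum_{|I|=w}\E S_I^2\Big)^{1/2}.
\end{equation}

To bound $\E S_I^2$, condition on the signal arrivals inside $I$. Let Alice hold the noise in $I$, and let Bob hold everything else. Their inputs are independent, and they stay independent given $\pi_I$. So $S_I=\ip{Y_I,\E[Z_I\mid\pi_I]}$. The coordinates of $Y_I$ are independent and symmetric. Each is nonzero with probability at most $2xw$: for $w<w_0$ this requires a signal in the sibling of $I$, and $2xw_0\ge1$.

Write $Z_I=\sum_{i\ge1}X^{(i)}$, where $X^{(i)}_j$ is the sign of the $i$-th noise arrival of pair $j$ in $I$, or $0$ if there is none. Lemma~\ref{lemma:ghd} applies to each $X^{(i)}$ with $\nu=2xw$ and $c=2\ell s$. We use it for $i=O(K)$. The number of noise arrivals of a pair is Poisson with mean at most $2$, so the remaining terms together have second moment at most $1/(nT)\lesssim xw$. Therefore $\E S_I^2\lesssim K^2xw\ell s$, and \eqref{eq:level} is $O(K\sqrt{x\ell sT})$. Summing over the levels and dividing by $v\ge x/4$ completes the proof.
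\end{proof}

\section{The tradeoff for relative error}\label{sec:rel}

We now prove the two parts of Theorem~\ref{thm:rel}.

\subsection{The lower bound}

Take an $(\ell,s,t)$-algorithm with error $\eps$. Run $O(\log(1/\eps))$ copies on disjoint parts of a longer stream, take the median, clip it to $[0,1]$, and apply Lemma~\ref{lemma:poisson}. We get a Poisson algorithm with
\begin{equation}\label{eq:FG}
|F(p)-\min(G(p),1)|\le2\eps\qquad\text{whenever }\sum_jp_j\le1/2 .
\end{equation}
For a suitable $B=\ell st\,(\log(nt)/\eps)^{O(1)}$ with $B\ge1/\eps$, the following hold.
\begin{enumerate}
\item[(i)] A perturbation as in Theorem~\ref{thm:spread} with $\eta\le1/B$ changes $\E F$ by at most $\eps$.
\item[(ii)] The advantage in a needle problem with $\phi\Delta(p,q)\le1/B$ is at most $\eps$.
\item[(iii)] If $p,q\in[0,1/2]$ and $\Delta(p,q)\le1/B$, then $|g(p)-g(q)|\le5\eps$.
\end{enumerate}
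For (iii), note that the streams with a single item of rate $p$ or $q$ have statistical distance at most $\sqrt{T\Delta(p,q)}$. We first prove \eqref{eq:beta} up to a constant factor.

\begin{claim}\label{claim:coarse}
For all $p,q\in(0,1/2]$ we have $g(q)\le160\big(\frac qp\kappa(p)(1+B\Delta(p,q))+\frac\eps n\big)$.
\end{claim}

\begin{proof}
Suppose not, and consider the needle problem with $m=\eps/\kappa(p)$ and $k=40\eps/g(q)$. Then $m,k\le n/4$ and $\phi\le1/(4+4B\Delta)$, so (ii) applies. In both distributions the total rate has mean at most $\eps$, and so it exceeds $1/2$ with probability at most $2\eps$. In the haystack $\E G\le\eps$, so $\E F\le5\eps$. In the planted distribution, the contribution $G'$ of the needles satisfies
$$\E\min(G',1)\ge1-\E e^{-G'}\ge1-e^{-kg(q)/2}\ge18\eps .$$
So $\E F\ge14\eps$, which contradicts (ii).
\end{proof}

The next two claims remove the constant factor when $p$ and $q$ are close.

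\begin{claim}\label{claim:near}
If $\Delta(p,q)\le\eps^2/(100B)$ and $\max(p,q)\ge1/B$, then $|q-p|\le\eps p/4$ and $|g(q)-g(p)|\lesssim\eps\kappa(p)$.
\end{claim}

\begin{proof}
From $(q-p)^2\le4\max(p,q)\Delta$ we get $|q-p|\le\eps p/4$ and $(q-p)^2\le\eps^2p/B$. If $\kappa(p)\ge10^{-3}$ we are done by (iii). Otherwise define $r$ by $(1-\eps)q+\eps r=p$. Then $|r-p|\le p/4$ and $(r-p)^2\le p/B$, so Claim~\ref{claim:coarse} gives $g(q),g(r)\le500\kappa(p)$.

Take $m=\lfloor10^{-3}/\kappa(p)\rfloor$ items of rate $p$. Move each independently to $q$ with probability $1-\eps$, and to $r$ otherwise. Both $G$ and the total rate always stay below $1/2$. By (i) and \eqref{eq:FG}, $m\,|(1-\eps)g(q)+\eps g(r)-g(p)|\le5\eps$, and the claim follows.
\end{proof}

\begin{claim}\label{claim:tiny}
Let $q_0=1/B$. If $0<p\le q_0$ then $|g(p)-p\,g(q_0)/q_0|\lesssim\eps\kappa(p)$.
\end{claim}

\begin{proof}
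By (iii) we have $g(p),g(q_0)\le5\eps$, so we may assume $\kappa(p)<10^{-3}$. Take $m=\lfloor10^{-3}/\kappa(p)\rfloor$ items of rate $p$. Move each independently to $q_0$ with probability $p/q_0$, and to $0$ otherwise. Then (i) applies. Claim~\ref{claim:coarse} gives $g(q_0)\le500\kappa(p)q_0/p$. So the new value of $G$ has mean at most $1/2$ and variance $O(\eps)$, which implies $\E(G-1)^+\lesssim\eps$. By Chebyshev's inequality, the total rate exceeds $1/2$ with probability at most $q_0\le\eps$. Hence \eqref{eq:FG} gives $m\,|g(p)-p\,g(q_0)/q_0|\lesssim\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}, part 1]
We verify \eqref{eq:beta} with $\beta=O(B/\eps^2)$ and with $O(\eps)$ in place of $\eps$. If $\Delta(p,q)\ge\eps^2/(100B)$, it follows from Claim~\ref{claim:coarse}. If $\Delta(p,q)$ is smaller and $\max(p,q)\ge1/B$, it follows from Claim~\ref{claim:near}. In the remaining case $p,q\le1/B$, and two applications of Claim~\ref{claim:tiny} give
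$$
g(q)\le\frac qp\big(g(p)+O(\eps)\kappa(p)\big)+O(\eps)\kappa(q).
$$
Here $B\Delta\le1$, so $\kappa(q)\lesssim\frac qp\kappa(p)+\frac1n$ by Claim~\ref{claim:coarse}.
\end{proof}

\subsection{An algorithm which holds one item}

Round $\beta$ up to an integer, and let $\gamma(q)=(g(q)-\eps/n)^+/q$. Taking $p=1/2$ in \eqref{eq:beta} gives $\gamma\le8\beta$. In this subsection $L=C\log(n\beta/\eps)$, and $W$ is the least power of two above $4\beta L/\eps$. The following trial drops its item as soon as the counts rule out that $\gamma$ is large. The supremum of the empty set is $0$.

\medskip
\begin{algorithm}[H]
\caption{HoldOneItem}
\DontPrintSemicolon
Read a sample $j$, and fail if it is blank\;
Sample $\theta\in[0,8\beta]$ uniformly, using the random string\;
\For{$w=1,2,4,\ldots,W$}{
Let $X$ be the number of occurrences of $j$ in the next $w$ samples\;
Let $U_w=\sup\{\gamma(q): q\in(0,1/2],\ \Delta(q,X/w)\le L/w\}$\;
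Fail if $U_w<\theta$\;
}
Succeed\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:rel}, part 2]
Let $h=\lceil\eps^{-2}\rceil$. Run trials one after another until there are $h$ successes or $8\beta h$ trials. Output the number of successes divided by $h$. This needs one item and a constant number of counters.

Suppose that the item of a trial has probability $p$. By the Chernoff bound, $\Delta(p,X/w)\le L/w$ except with probability $2e^{-L}$. In this event \eqref{eq:beta} gives
\begin{equation}\label{eq:U}
\gamma(p)\le U_w\le\frac{g(p)+\kappa(p)(\eps+4\beta L/w)}p .
\end{equation}
Let $\mu=8\beta\Pr[\text{success}]$. Item $j$ is chosen with probability $p_j$, and $\sum_j\kappa(p_j)\le G+2$. So the lower bound in \eqref{eq:U} for all $w$, and the upper bound for $w=W$, give
$$
G-2\eps\le\mu\le G+2\eps(G+2)+\eps .
$$
Thus $\min(\mu,1)=\min(G,1)\pm O(\eps)$. The output is distributed as $\min(1,Z/h)$, where $Z$ is binomial with mean $h\mu$. By Chebyshev's inequality it equals $\min(\mu,1)\pm O(\eps)$ with probability $0.9$.

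By \eqref{eq:U}, a trial reaches the stage of length $2w$ with probability $O((G+2)(1/\beta+L/w))$. So it uses $O((G+2)L^2/\eps)$ samples in expectation. The expected number of trials is at most $8\beta h/\max(1,\mu)\lesssim\beta h/(G+2)$. By Wald's identity the expected number of samples is $O(\beta L^2/\eps^3)$. We stop after ten times this number.
\end{proof}

\section{The tradeoff for additive error}\label{sec:add}

This section proves Theorem~\ref{thm:add}. Let $D=L^2$ and
$$
\Lambda(x)=\frac{\sqrt{t\min(S,N(x))}}{N(x)} .
$$
The function $\Lambda$ is nondecreasing. It satisfies $\Lambda(cx)\le c\Lambda(x)$ for $c\ge1$, and $1/N(x)\lesssim\Lambda(x)/\sqrt t$ for $x\le1$. The number $M(t,S)$ is the least $M$ such that $E_1(J)\le M\omega(J)\Lambda(b)$ for all $J=[a,b]\subset[0,1/2]$ of width at least $1/\sqrt t$.

\subsection{The lower bound}

Let $S=\ell s$, and let $r$ be the error of an $(\ell,s,t)$-algorithm. We may assume $|\hat G|\le n\|g\|_\infty$. If two distributions over inputs have fixed values of $G$ and cannot be distinguished with advantage $1/2$, then these values differ by $O(r)$. For example, moving a single item from $0$ to any $x$ in $O(\sqrt t)$ steps of width $1/(10\sqrt t)$ shows that $\|g\|_\infty/\sqrt t\lesssim r$.

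\begin{claim}\label{claim:A}
$A(t)\lesssim r$.
\end{claim}

\begin{proof}
By linear programming duality, there are an interval $J=[a,b]$ of width $1/\sqrt t$ and a finitely supported signed measure $\sigma=\sigma^+-\sigma^-$ on $J$ with the following properties: it annihilates polynomials of degree at most $D$, $\int d|\sigma|/N=1$, and $\int g\,d\sigma\ge A(t)/2$.

Let $m=\max(1,\lfloor N(b)/2\rfloor)$ if $a\ge b/4$, and $m=n$ otherwise. In both cases $\sigma^+$ and $\sigma^-$ have the same mass, which is at most $N(a)/2\le8m$. Define two distributions over inputs by giving $m$ items independent rates from $\sigma^\pm/(8m)$, with the remaining probability at $0$. Their values of $\E G$ differ by at least $A(t)/16$. If $a\ge b/4$, the total rate is at most $1/2$. Otherwise $b\le4/t$ and the total rate has mean at most $1/8$, so it exceeds $1/2$ with probability $e^{-\Omega(t)}$.

Apply Lemma~\ref{lemma:poisson} with $d=L$. Let $\mathrm{Poi}(\mu)$ denote the Poisson distribution. By Cauchy--Schwarz with respect to $\mathrm{Poi}(Tb)$,
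$$
\Big\|\int\mathrm{Poi}(Tx)\,d\sigma(x)\Big\|_1^2\le\sum_{i>D}\frac{\big(\int(Tx-Tb)^id\sigma\big)^2}{i!\,(Tb)^i}\le\|\sigma\|_1^2\sum_{i>D}\frac{(4T/t)^i}{i!}\le\|\sigma\|_1^2\,2^{-D}.
$$
So the two Poisson streams have statistical distance $O(n2^{-D/2})$. Each of the error probabilities above, multiplied by $n\|g\|_\infty$, is $O(\|g\|_\infty/\sqrt t)=O(r)$. Hence the two values of $\E G$ differ by $O(r)$.
\end{proof}

\begin{claim}\label{claim:local}
Let $x_0=1/(tD^2)\le x\le1/2$ and $J\subset[x/4,x]$. Then $E_1(J)\le L^{O(1)}r\,\Lambda(x)\,(\omega(J)+1/\sqrt t)$.
\end{claim}

\begin{proof}
Let $h_0=L^{-c}\sqrt{x/(t\min(S,N(x)))}$ for a large constant $c$. We first show that if $0<h\le h_0$ and $u,v,u+h,v+h\in J$, then
\begin{equation}\label{eq:mixed}
|g(u+h)-g(u)-g(v+h)+g(v)|\lesssim r/N(x).
\end{equation}
Compare $\pairs(u,v+h)$ and $\pairs(u+h,v)$ with $m=\max(1,\lfloor N(x)/4\rfloor)$ pairs. The values of $G$ differ by $m$ times the left side of \eqref{eq:mixed}. If $N(x)\le4S$, the two streams of $t$ samples have squared Hellinger distance $O(tmh^2/x)$, which is small. Otherwise the total rate is at most $1/2$. Then the advantage is small by Lemma~\ref{lemma:poisson} and Theorem~\ref{thm:drift}, where we take $T=tL^{O(1)}\ge1/x_0$. This proves \eqref{eq:mixed}.

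A second difference $g(y+2\delta)-2g(y+\delta)+g(y)$ inside $J$ is a sum of $\lceil\delta/h_0\rceil$ expressions as in \eqref{eq:mixed}. So it is at most $\xi=O((1+|J|/h_0)\,r/N(x))$ in absolute value. Let $f$ be $g$ minus its chord over $J$. Every point of $J$ is the midpoint of an endpoint of $J$ and another point of $J$. Hence $2\sup_J|f|\le\sup_J|f|+\xi$, and $E_1(J)\le\xi$. The claim follows from $|J|\le2\sqrt x\,\omega(J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}, part 1]
It remains to show that $E_1(J)\le L^{O(1)}r\,\omega(J)\Lambda(b)$ for $J=[a,b]$ of width at least $1/\sqrt t$. If $a\ge b/4$ this is Claim~\ref{claim:local}. Otherwise $\omega(J)\ge\sqrt b/2$ and $b\ge1/t$, and we approximate $g$ on all of $[0,b]$.

For each $x=b2^{-i}\ge x_0$, Claim~\ref{claim:local} gives an affine function within $\xi=L^{O(1)}r\sqrt b\,\Lambda(b)$ of $g$ on $[x/4,x]$. The functions for $x$ and $x/2$ are within $2\xi$ of each other on $[x/4,x/2]$, and hence within $O(\xi)$ on $[0,x]$. So the first of them, say $f$, is within $O(L\xi)$ of $g$ on $[x_0,b]$.

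By Claim~\ref{claim:A}, some polynomial $P$ of degree at most $D$ is within $O(r/N(b))=O(\xi)$ of $g$ on $[0,1/t]$. Thus $P-f$ is $O(L\xi)$ on $[x_0,1/t]$. Since $x_0=1/(tD^2)$, the extremal growth of Chebyshev polynomials shows that it is $O(L\xi)$ on $[0,x_0]$ as well. Hence $E_1([0,b])\lesssim L\xi$.
\end{proof}

\subsection{A multilevel algorithm}

Write $\cR=\cR(t,S)$. A \emph{window} of length $w$ is a block of $\mathrm{Poi}(w)$ consecutive samples. In it the items have independent counts $\mathrm{Poi}(wp_j)$. We call a contribution to an error \emph{negligible} if it is at most $\cR(nt)^{-10}$, and a contribution to a second moment negligible if it is at most the square of this. As $\|g\|_\infty\le\cR\sqrt t$, events of probability $e^{-\Omega(L)}$ will contribute negligibly.

Extend $g$ by $g(1/2+u)=2g(1/2)-g(1/2-u)$ for $u\le1/2$, and by zero beyond $1$. For $p\le1/2$ and $1\le w\le t$, let $J_w(p)=\{y\ge0:\Delta(y,p)\le L/w\}$. The empirical rate of an item of probability $p$ in a window of length at least $w$ lies in $J_w(p)$, except with probability $2e^{-L}$. With $x=\max(p,1/w)$ we have
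\begin{equation}\label{eq:E1}
E_1(J_w(p))\le L^{O(1)}\cR\,\Lambda(x)/\sqrt w .
\end{equation}
For $w\le100L$ this follows from $\|g\|_\infty\le\cR\sqrt t$. For larger $w$ it follows from the definition of $M$, since $J_w(p)\subset[0,4Lx]$ has width $\Theta(\sqrt{L/w})$. If the interval crosses $1/2$, use an affine approximation to the left of $1/2$ which passes through $(1/2,g(1/2))$, and reflect it.

\begin{claim}\label{claim:levels}
For $w=1,2,4,\ldots,t$ there is an estimator $V_w$, computed from the counts of one item in $L^{O(1)}$ windows of length $w$, which is zero if the item does not appear. If the item has probability $p$ and $x=\max(p,1/w)$, then up to negligible terms
$$
\Big|\sum_w\E V_w-g(p)\Big|\lesssim\frac\cR{N(p)},\qquad
\E V_w^2\le L^{O(1)}\cR^2\cdot\frac px\cdot\frac{\Lambda(x)^2}w .
$$
\end{claim}

\begin{proof}
For $w<t$ let $X,X'$ be the counts in two windows. Set $V_1=g((X+X')/2)$, and for $1<w<t$ set
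$$
V_w=g\Big(\frac{X+X'}{2w}\Big)-\frac12g\Big(\frac Xw\Big)-\frac12g\Big(\frac{X'}w\Big).
$$
This expression vanishes for affine functions, and it is nonzero with probability at most $2p/x$. So \eqref{eq:E1} bounds its second moment. For $V_1$ we use $\|g\|_\infty\le\cR\sqrt t$. The means telescope to $\E g(\mathrm{Poi}(tp)/t)$.

To define $V_t$, let $T=tD^4$. Use $D^4$ windows to compute an empirical rate $\hat p$. Let $J\subset[0,1/2]$ be the interval of width $1/\sqrt t$ whose center, on the square-root scale, is closest to $\sqrt{\hat p}$. Let $P$ have degree at most $D$ and satisfy $|g-P|\lesssim\cR/N$ on $J$. If $0\in J$ we subtract the constant term, which is $O(\cR/n)$, so that $P(0)=0$. Let $X_1,\ldots,X_{D^4}$ be the counts in new windows and let $X$ be their sum. Let $\hat P$ be the unbiased estimator of $P(p)$, obtained by replacing $p^i$ with $X(X-1)\cdots(X-i+1)/T^i$. Set
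$$
V_t=\hat P-D^{-4}\sum_ig(X_i/t).
$$
Except with probability $e^{-\Omega(D^4)}$ we have $p\in J$, and moreover $J=[0,1/t]$ if $p\le1/(16t)$. The exceptional event is negligible, since $\E[\hat P^2\mid J]\le\cR^2(nt)^{O(D)}$ for every $J$. This proves the bound on the bias.

Let $\xi$ be the right side of \eqref{eq:E1} for $w=t$. Let $f$ be an affine function within $2\xi$ of $g$ on $J_t(p)\supset J$, with $f(0)=0$ if $p\le1/t$. Subtracting $f$ from both $g$ and $P$ does not change $V_t$. Each term $(g-f)(X_i/t)$ has second moment $O(\xi^2p/x)$. The polynomial $Q=P-f$ is $O(\xi)$ on $J$, and the Charlier expansion of its unbiased estimator gives
$$
\E\hat Q^2=\sum_{i\ge0}\frac{(p/T)^i}{i!}\,Q^{(i)}(p)^2 .
$$
Since $|J|\gtrsim\sqrt{x/t}$, Markov's inequality for polynomials gives $|Q^{(i)}|\lesssim\xi\cdot O(D^2\sqrt{t/x})^i$ on $J$. So the terms with $i\ge1$ sum to $O(\xi^2p/x)$. Finally $Q(p)^2\lesssim D^4\xi^2p/x$, where for $p\le1/(16t)$ we use $Q(0)=0$ and the bound on $Q'$.
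\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}, part 2]
Since $\sum_j1/N(p_j)\le2$, it suffices to estimate the sum of $\E V_w$ over all items, for each $w$, with standard deviation $L^{O(1)}\cR$. We do so by sampling items, giving frequent items a higher chance.

Fix $w$. The \emph{class} of an item is determined by a pilot part of the stream. It is the largest power of two $x\in(1/w,1]$ such that the item appears at least $L$ times in the initial window of length $L/x$, or $1/w$ if there is no such $x$. Whether the class is $x$ depends only on the initial window of length $L/x$. Except with probability $e^{-\Omega(L)}$, the class is within a constant factor of $\max(p_j,1/w)$.

A trial for class $x$ selects each item independently with probability $\alpha=\min(S,N(x))/N(x)$, using the random string. It reads a pilot window of length $L/x$, and then the windows needed for $V_w$. It returns $1/\alpha$ times the sum of $V_w$ over the selected items of class $x$. Only selected items which appear during the trial have to be stored. The trial has length $L^{O(1)}w$, but after the pilot it follows only items of class $x$, and for $x>1/w$ these have already appeared. Since $\sum_j\min(1,p_j/x)\le2N(x)$, the expected number of stored items is at most $\alpha L^{O(1)}N(x)\le L^{O(1)}S$. By the Chernoff bound, the same bound holds except with probability $e^{-\Omega(L)}$.

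For each class $x$, average $t/w$ trials on disjoint parts of the stream. The sum of these averages over the classes has the required mean. By independence of the items and Claim~\ref{claim:levels}, the average for class $x$ has variance at most
$$
\frac wt\cdot\frac1\alpha\cdot L^{O(1)}\cR^2\,\frac{\Lambda(x)^2}w\sum_j\min(1,p_j/x)\le L^{O(1)}\cR^2 .
$$
There are $O(L^2)$ pairs $(w,x)$, and each uses $tL^{O(1)}$ samples. We abort if the space or sample bound is exceeded, clip the output to $\pm n\|g\|_\infty$, and round all numbers to $L^{O(1)}$ bits. These changes increase the error only negligibly.
\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:rel} determines the least value of $\ell st$, but not how few samples suffice when the space is large. It also loses a factor polynomial in $1/\eps$. We would like a single formula which contains both of our main theorems.

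Our bounds are tight for each statistic, in the worst case over distributions. We do not know whether counting a few sampled items is optimal for distinguishing every \emph{fixed} pair of distributions, up to relabeling. A test case is to estimate the fraction of items with probability $2/N$, given that all nonzero probabilities are $1/N$, $2/N$ or $3/N$. For accuracy $\eps\ge N^{-1/2}$ we expect that $\ell st$ must be about $N/\eps^2$, but Theorem~\ref{thm:spread} gives only about $N/\eps$.

\end{document}
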